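\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cz}{Calder\'on--Zygmund}

\begin{document}

\title[The $A_2$ theorem without doubling]{The $A_2$ theorem in a separable metric space without doubling assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the linear $A_2$ bound, and the sharp $A_p$ bounds, for \cz\ operators and their maximal truncations on an arbitrary separable metric space with an upper doubling measure. The measure need not be doubling and the space need not be geometrically doubling. The characteristic of the weight is taken over balls, and it may even be normalized by the measure of any fixed dilate of the ball. There are three ingredients: a stopping time which acts on Lipschitz radius functions instead of dyadic cubes; a weak type estimate which uses only the Vitali covering lemma; and a martingale argument which charges every non-doubling scale to the last doubling ball selected above it.
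\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Nazarov, Reznikov and Volberg \cite{NRV} extended Hyt\"onen's solution \cite{Hyt} of the $A_2$ conjecture to metric spaces in the following form.

\begin{theorem}[\cite{NRV}]\label{thmNRV}
Suppose that $X$ is a geometrically doubling metric space, $\mu$ is a doubling measure on $X$, and $T$ is a \cz\ operator with a H\"older continuous kernel. Then $\|T\|_{L^2(w)\to L^2(w)}\le C[w]_{A_2}$, where $[w]_{A_2}$ is the Muckenhoupt characteristic over balls.
\end{theorem}

Proofs by sparse domination are now available in this setting \cite{AV,Lor,CDPV}, and the method of Lacey \cite{Lac} and Lerner \cite{Ler} allows Dini continuous kernels. However, the operators in \cite{NRV} are defined for every \emph{upper doubling} measure, and the doubling of $\mu$ is an extra hypothesis. One would like to know whether it is needed.

For measures of polynomial growth on $\R^d$, Orobitg and P\'erez \cite{OP} proved boundedness for $A_p$ weights, and Tolsa \cite{Tol07} characterized the weights for which all \cz\ operators are bounded. These results do not address the sharp dependence on the weight. Conde-Alonso and Parcet \cite{CP} obtained a quadratic $A_2$ bound, and pointed out that a previously announced linear bound had not been justified. In metric spaces, the strongest result known to us is due to Volberg and Zorin-Kranich. We state it for $p=2$, with $\sigma=w^{-1}$.

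\begin{theorem}[\cite{VZ}]\label{thmVZ}
Suppose that $X$ is geometrically doubling, $\mu$ is upper doubling, $T$ is a \cz\ operator with a Dini continuous kernel, and $\alpha\ge200$. Then the maximal truncation of $T$ has norm on $L^2(w)$ at most a constant multiple of
\begin{equation}\label{cellchar}
V(w)=\sup_Q\frac{\sigma(200B(Q))}{\mu(\alpha B(Q))}\cdot\frac{w(Q)}{\mu(Q)} .
\end{equation}
Here $Q$ runs over the David--Mattila cells of $\mu$, and $B(Q)\subset Q\subset 28B(Q)$ are the associated balls.
\end{theorem}

For doubling $\mu$ this is Theorem \ref{thmNRV} again. In general a cell can have much smaller measure than the balls around it, so \eqref{cellchar} is not the usual characteristic. The authors of \cite{VZ} themselves remark that a definition through cells is not fully satisfactory.

Two other lines of work are close to ours. A preprint of Villarroya \cite{Vil} states a sparse bound for the bilinear form of $T$ over finitely many dyadic grids, for H\"older kernels and measures of power growth on $\R^d$. A bound of that kind gives the linear estimate for $T$ in terms of the characteristic over cubes, so we claim no priority for this special case. Sharp bounds for martingale transforms and Haar shifts with non-doubling measures are proved in \cite{TTV,Lac,GL}, with characteristics tied to the filtration.

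We remove both doubling hypotheses from Theorem \ref{thmNRV}, and we also weaken the condition on the weight. For $1<p<\infty$, $\rho\ge1$ and $\sigma=w^{-1/(p-1)}$ put
\begin{equation}\label{char}
[w]_{p,\rho}=\sup_{B}\frac{w(B)\,\sigma(B)^{p-1}}{\mu(\rho B)^p},
\end{equation}
where $B$ runs over balls. Then $[w]_{p,1}$ is the usual $A_p$ characteristic, and $[w]_{p,\rho}$ decreases as $\rho$ grows. Classes of this type were considered on $\R^d$ by Komori \cite{Kom} and by Hu and Yang \cite{HY}.

\subsection{Structure of the paper}
The argument divides into three parts.
\begin{enumerate}
\item Sections \ref{first}--\ref{maindef} give a pointwise domination of the maximal truncation $T_*$. The stopping rule is modelled on \cite{Lac,Ler}, and the geometric decay along non-doubling scales is used as in \cite{VZ}. The difference is that each step produces a Lipschitz function rather than a family of cubes. The Lipschitz regularization of a radius is a known device; we take it from \cite{Tol07}.
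\item The domination needs the weak type $(1,1)$ of $T_*$. Section \ref{weaksec} proves it in our generality, adapting ideas of Nazarov--Treil--Volberg \cite{NTV} and Tolsa \cite{Tol01}.
\item Section \ref{martsec} estimates the dominating operator. Only doubling balls are ever selected, and these can be organized into boundedly many nested families even if $X$ is not geometrically doubling. We then use a version of the weighted maximal function argument of \cite{CMP,Moen} in which the non-doubling scales borrow their sparseness from doubling balls.
\end{enumerate}
The parts are put together in Section \ref{appl}, and they yield the following theorem.

\begin{theorem}[$A_2$ theorem without doubling]\label{main}
Let $X$ be a separable metric space, $\mu$ an upper doubling measure on $X$, and $T$ a \cz\ operator with a Dini continuous kernel. For all $1<p<\infty$ and $\rho\ge1$,
\[
\|T\|_{L^p(w)\to L^p(w)}+\|T_*\|_{L^p(w)\to L^p(w)}\le C\,[w]_{p,\rho}^{\max(1,\frac1{p-1})}.
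\]
In particular, $\|T\|_{L^2(w)\to L^2(w)}\le C[w]_{A_2}$. The constant depends only on $p$, $\rho$, the upper doubling constant, the constants of the kernel, and $\|T\|_{L^2(\mu)\to L^2(\mu)}$.
\end{theorem}

The terms are defined in Sections \ref{first}, \ref{second} and \ref{appl}. The exponent is optimal already for the Hilbert transform \cite{Buc}. To our knowledge, the linear bound in terms of $[w]_{A_2}$ is new even for non-doubling measures on general geometrically doubling spaces. In Section \ref{compare} we check that $[w]_{2,\rho}\le V(w)$ for large $\rho$, so that Theorem \ref{main} contains Theorem \ref{thmVZ}. We also show there that, already on the real line, the theorem applies to weights outside $A_2$.

\section{First step: doubling balls and radius functions}\label{first}

From now on $(X,d)$ is a separable metric space and $\mu$ is a nonzero Borel measure on it. Balls are open and come with a specified center and radius. If $B=B(x,r)$, then $cB=B(x,cr)$.

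\begin{defin}[\cite{Hyt10}]
The measure $\mu$ is \emph{upper doubling} if there is a function $\lambda\colon X\times(0,\infty)\to(0,\infty)$, nondecreasing in the second variable, such that
\[
\mu(B(x,r))\le\lambda(x,r),\qquad \lambda(x,2r)\le C_\lambda\,\lambda(x,r)\qquad(x\in X,\ r>0).
\]
\end{defin}

By separability the complement of $\supp\mu$ has measure zero, and we discard it. Thus every ball has finite positive measure. Separability also implies that every disjoint family of balls is countable.

Fix $\rho\ge1$. Let $\Lambda$ be the smallest power of $2$ with $\Lambda\ge2^{12}\rho$, and put
\[
D=C_\lambda^{\log_2\Lambda},\qquad\beta=2D .
\]
Then $\lambda(x,\Lambda r)\le D\lambda(x,r)$. We call a ball $B$ \emph{doubling} if $\mu(\Lambda B)\le\beta\mu(B)$.

\begin{lemma}\label{chain}
Let $B=B(x,r)$ and $k\ge0$. If none of the balls $\Lambda^jB$, $0\le j<k$, is doubling, then $\mu(B)\le2^{-k}\lambda(x,r)$. Consequently, for every ball $B$, infinitely many of the balls $\Lambda^jB$, $j\ge0$, are doubling.
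\end{lemma}

\begin{proof}
We have $\mu(B)\le\beta^{-k}\mu(\Lambda^kB)\le\beta^{-k}D^k\lambda(x,r)$. The second claim follows because every ball has positive measure.
\end{proof}

The following objects will play the role of the generations of stopping cubes.

\begin{defin}
A \emph{radius function} is a bounded function $r\colon X\to[0,\infty)$ such that $|r(x)-r(y)|\le d(x,y)/\Lambda$ for all $x,y$. We write $P(x)=B(x,r(x))$, with $P(x)=\emptyset$ if $r(x)=0$.
\end{defin}

Directly from the definition,
\begin{equation}\label{lip}
d(x,y)\le\tfrac\Lambda2\,r(x)\quad\Longrightarrow\quad\tfrac12r(x)\le r(y)\le\tfrac32r(x).
\end{equation}

\begin{lemma}\label{meet}
If $0<c\le\Lambda/4$ and $cP(x)\cap cP(y)\ne\emptyset$, then $\frac12r(x)\le r(y)\le2r(x)$ and $d(x,y)<3c\min(r(x),r(y))$. In particular,
\[
\{z: d(y,z)\le r(y)\}\subset(3c+2)P(x).
\]
\end{lemma}

\begin{proof}
We have $d(x,y)<c(r(x)+r(y))\le\frac\Lambda2\max(r(x),r(y))$. Apply \eqref{lip} at the point with the larger radius. The remaining claims follow from the triangle inequality.
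\end{proof}

The next lemma is our substitute for geometric doubling.

\begin{lemma}\label{color}
Let $r$ be a radius function and $\cS$ a family of pairwise disjoint doubling balls of the form $P(z)$. Then $\cS$ can be colored with at most $\beta^2$ colors so that $100B\cap100B'=\emptyset$ for any two distinct balls $B,B'$ of the same color.
\end{lemma}

\begin{proof}
Fix $B\in\cS$, and let $B'\in\cS$ satisfy $100B\cap100B'\ne\emptyset$. By Lemma \ref{meet}, $B'\subset\Lambda B$ and $B\subset\Lambda B'$. Hence
\[
\mu(\Lambda B)\le\beta\mu(B)\le\beta\mu(\Lambda B')\le\beta^2\mu(B').
\]
These balls $B'$ are disjoint subsets of $\Lambda B$, so there are at most $\beta^2$ of them, counting $B$ itself. Now enumerate $\cS$ and color the balls one at a time.
\end{proof}

\section{Second step: technical lemmata on the kernel}\label{second}

\begin{defin}\label{czo}
A \emph{\cz\ operator} with a Dini continuous kernel is a bounded linear operator $T$ on $L^2(\mu)$ such that, for every $f\in L^2(\mu)$ with bounded support,
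\[
Tf(x)=\int K(x,y)f(y)\,d\mu(y)\qquad\text{for a.e. }x\notin\supp f .
\]
Here $K$ is a Borel function defined off the diagonal, and
\begin{gather}
|K(x,y)|+|K(y,x)|\le\frac{C_K}{\lambda(x,d(x,y))},\label{size}\\
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\le\frac{\omega\big(d(x,x')/d(x,y)\big)}{\lambda(x,d(x,y))}.\label{smooth}
\end{gather}
Condition \eqref{smooth} is required when $d(x,x')\le\frac12d(x,y)$, and $\omega$ is a nonnegative nondecreasing function with $\sum_{j\ge1}\omega(2^{-j})<\infty$.
\end{defin}

\begin{remark}
This includes the operators of \cite{NRV}, where $\omega(t)=Ct^\ep$ and the factor $\frac12$ is an unspecified constant. Indeed, one may replace $\lambda$ by the smaller dominating function $\inf_z\lambda(z,r+d(x,z))$, whose values at $(x,r)$ and $(y,r)$ are comparable when $d(x,y)\le r$ (see \cite{HYY}). After that, \eqref{size} implies \eqref{smooth} whenever $d(x,x')$ is comparable to $d(x,y)$.
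\end{remark}

We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on the quantities listed in Theorem \ref{main}. Norms without further indication are taken with respect to $\mu$. For $f\in L^1(\mu)$ put
\begin{gather*}
T_sf(x)=\int_{d(x,y)>s}K(x,y)f(y)\,d\mu(y),\qquad T_*f(x)=\sup_{s>0}|T_sf(x)|,\\
\cN f(x)=\sup\{|T_sf(y)| : s>0,\ y\in X,\ d(x,y)<\Lambda s\}.
\end{gather*}
The integral converges absolutely and is right continuous in $s$. Hence $T_*f$ is Borel, while $\cN f$ is lower semicontinuous. We also use the maximal function
\[
Mf(x)=\sup_{r>0}\frac1{\mu(B(x,5r))}\int_{B(x,r)}|f|\,d\mu .
\]
By the Vitali $5r$-covering lemma, $\mu\{Mf>t\}\le\|f\|_1/t$. Clearly $M1\le1$.

\begin{lemma}\label{kernel}
Let $f$ be integrable on balls.

\textup{(a)} Let $B=B(x,s)$, let $k\ge0$ be the smallest integer for which $\Lambda^kB$ is doubling, and put $r=\Lambda^ks$. Then
\[
\int_{s\le d(x,y)\le3r}\big(|K(x,y)|+|K(y,x)|\big)|f(y)|\,d\mu(y)\lesssim Mf(x).
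\]

\textup{(b)} If $r>0$ and $d(x,x')\le r$, then
\[
\int_{d(x,y)>2r}\big(|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\big)|f(y)|\,d\mu(y)\lesssim Mf(x).
\]
\end{lemma}

\begin{proof}
(a) The domain is covered by the annuli $\Lambda^{j+1}B\setminus\Lambda^jB$, $0\le j\le k$. The $j$th annulus contributes at most $C_KMf(x)\,\mu(\Lambda^{j+2}B)/\lambda(x,\Lambda^js)$. We have
\[
\mu(\Lambda^{j+2}B)\le2^{j+2-k}\lambda(x,\Lambda^{j+2}s)\le2^{j+2-k}D^2\lambda(x,\Lambda^js),
\]
by Lemma \ref{chain} if $j+2\le k$, and by upper doubling otherwise. Sum over $j$.

(b) For $j\ge1$, the annulus $2^jr<d(x,y)\le2^{j+1}r$ contributes at most
\[
\omega(2^{-j})\,\frac{\mu(B(x,5\cdot2^{j+2}r))}{\lambda(x,2^jr)}\,Mf(x)\le C_\lambda^5\,\omega(2^{-j})Mf(x).\qedhere
\]
\end{proof}

The proof of the next statement is deferred to Section \ref{weaksec}.

\begin{lemma}\label{weak}
There is a constant $C_{\cN}\lesssim1$ such that $\mu\{\cN f>t\}\le C_{\cN}\|f\|_1/t$ for all $t>0$ and all $f\in L^1(\mu)$ with bounded support.
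\end{lemma}

\section{Main definition and the domination theorem}\label{maindef}

\begin{defin}[Sparse schemes]\label{scheme}
A \emph{sparse scheme} is a sequence of radius functions $r_n$ and families of balls $\cS_n$, $n\ge0$, with the following properties. We write $P_n(x)=B(x,r_n(x))$.
\begin{enumerate}
\item[(S1)] $r_{n+1}\le r_n/\Lambda$.
\item[(S2)] $\cS_n$ consists of pairwise disjoint doubling balls of the form $P_n(z)$.
\item[(S3)] For $B\in\cS_n$, the set $E_B=\{x\in B:r_{n+1}(x)=0\}$ satisfies $\mu(E_B)\ge\frac12\mu(B)$.
\end{enumerate}
With a sparse scheme we associate the operators
\[
\cA_mf(x)=\frac1{\mu(\frac\Lambda4P_m(x))}\int_{20P_m(x)}|f|\,d\mu,\qquad
S_kf=\sum_{n\ge0}\sum_{B\in\cS_n}\one_{5B}\,\cA_{n+k}f\quad(k\ge0),
\]
where $\cA_mf(x)=0$ if $r_m(x)=0$.
\end{defin}

A ball is always regarded as carrying its index $n$. By \eqref{lip}, $E_B\subset\{r_n>0\}\setminus\{r_{n+1}>0\}$ for $B\in\cS_n$. Together with (S1) and (S2), this shows that all the sets $E_B$ are pairwise disjoint.

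\begin{theorem}\label{dom}
Let $f\in L^1(\mu)$ have bounded support, and let $X_0\subset X$ be bounded. There is a sparse scheme such that
\[
T_*f(x)\lesssim\sum_{k\ge0}2^{-k}S_kf(x)\qquad\text{for every }x\in X_0 .
\]
\end{theorem}

\begin{proof}
\emph{The construction.} By Lemma \ref{chain} there is a doubling ball $B(x_0,R)$ with $X_0\cup\supp f\subset B(x_0,R/2)$. Put $r_0\equiv R$. Then $T_sf=0$ on $X_0$ for $s\ge R$.

Suppose that $r_n$ has been defined; this determines $\cA_n$. Let $\cS_n$ be a maximal disjoint subfamily of the doubling balls $P_n(z)$ with $r_n(z)>0$, and put
\[
U_n=\bigcup_{B\in\cS_n}5B .
\]
By \eqref{lip}, $r_n>0$ on $U_n$. By maximality and Lemma \ref{meet},
\begin{equation}\label{inU}
P_n(y)\subset U_n\quad\text{whenever $r_n(y)>0$ and $P_n(y)$ is doubling.}
\end{equation}
In particular $X_0\subset U_0$.

Let $\Gamma=4\beta C_{\cN}$. For $y\in U_n$, call a number $s\in(0,r_n(y)/\Lambda]$ \emph{bad for $y$} if
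\begin{equation}\label{bad}
|T_sf(y)-T_{r_n(y)}f(y)|>\Gamma\,\cA_nf(y),
\end{equation}
and let $b_n(y)$ be the supremum of the bad numbers, or $0$ if there are none. For $y\notin U_n$ put $b_n(y)=r_n(y)/\Lambda$. Define
\[
r_{n+1}(x)=\sup_{y\in X}\Big(b_n(y)-\frac{d(x,y)}\Lambda\Big)_+ .
\]
This is the least radius function which majorizes $b_n$. (No measurability of $b_n$ is needed.) Since $r_n/\Lambda$ is another such majorant,
\begin{equation}\label{sandwich}
b_n\le r_{n+1}\le r_n/\Lambda,\qquad\text{and hence}\qquad r_{n+1}=r_n/\Lambda\ \text{ outside }U_n .
\end{equation}
Thus (S1) and (S2) hold.

\emph{Verification of \textup{(S3)}.} Let $B\in\cS_n$ and $f_B=f\one_{5B}$. Suppose that $x\in B$ and $r_{n+1}(x)>0$. Then there is a point $y$ with $d(x,y)<\Lambda b_n(y)\le r_n(y)$, so $P_n(y)$ meets $B$. Lemma \ref{meet} with $c=1$ gives
\begin{equation}\label{incl}
\{z:d(y,z)\le r_n(y)\}\subset5B\subset20P_n(y),\qquad\tfrac\Lambda4P_n(y)\subset\Lambda B .
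\end{equation}
In particular $y\in U_n$, so some $s$ with $d(x,y)<\Lambda s$ is bad for $y$. By the first inclusion in \eqref{incl}, the left side of \eqref{bad} does not change if $f$ is replaced by $f_B$. It is therefore at most $2\cN f_B(x)$. By the other two inclusions, $\cA_nf(y)\ge\|f_B\|_1/(\beta\mu(B))$. We conclude that
\[
B\setminus E_B\subset\Big\{\cN f_B>\frac{2C_{\cN}\|f_B\|_1}{\mu(B)}\Big\}.
\]
This set is empty if $f_B=0$, and otherwise it has measure at most $\frac12\mu(B)$ by Lemma \ref{weak}.

\emph{The estimate of one step.} Let $x\in X_0$ and $r_m(x)>0$. Let $n\le m$ be the largest index with $x\in U_n$, and put $k=m-n$. We claim that
\begin{equation}\label{step}
|T_sf(x)-T_{r_m(x)}f(x)|\lesssim2^{-k}\cA_mf(x)\qquad\text{if $s>0$ and }r_{m+1}(x)\le s\le r_m(x).
\end{equation}
We first show that
\begin{equation}\label{decay}
\mu(\Lambda P_m(x))\le2^{1-k}D\,\lambda(x,r_m(x)).
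\end{equation}
For $k\le1$ this follows from upper doubling. If $k\ge2$, then $x\notin U_j$ for $n<j\le m$. By \eqref{sandwich}, $\Lambda^iP_m(x)=P_{m-i}(x)$ for $1\le i\le k-1$, and by \eqref{inU} none of these balls is doubling. So \eqref{decay} follows from Lemma \ref{chain} applied to $\Lambda P_m(x)$.

If $s\ge r_m(x)/\Lambda$, then \eqref{size} and \eqref{decay} bound the left side of \eqref{step} by
\[
\frac{C_KD}{\lambda(x,r_m(x))}\int_{20P_m(x)}|f|\,d\mu\le2^{1-k}C_KD^2\,\cA_mf(x).
\]
If $s<r_m(x)/\Lambda$, then \eqref{sandwich} shows that $x\in U_m$, that is $k=0$, and that $s\ge b_m(x)$. No number in $(s,r_m(x)/\Lambda]$ is then bad for $x$ at step $m$. By right continuity, the left side of \eqref{step} is at most $\Gamma\cA_mf(x)$. This proves \eqref{step}.

\emph{Summation.} Let $x\in X_0$ and $0<s<R$. Since $r_m(x)\to0$, there is $j$ with $r_{j+1}(x)\le s<r_j(x)$. As $T_Rf(x)=0$,
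\[
T_sf(x)=\big(T_sf(x)-T_{r_j(x)}f(x)\big)+\sum_{m<j}\big(T_{r_{m+1}(x)}f(x)-T_{r_m(x)}f(x)\big).
\]
Apply \eqref{step} to each term. Different values of $m$ give different pairs $(n,k)$, so
\[
|T_sf(x)|\lesssim\sum_{n,k\ge0}2^{-k}\one_{U_n}(x)\,\cA_{n+k}f(x)\le\sum_{k\ge0}2^{-k}S_kf(x).\qedhere
\]
\end{proof}

\section{Application to weights}\label{appl}

\begin{defin}
A \emph{weight} is a Borel function $w$ with $0<w<\infty$ almost everywhere. Given $1<p<\infty$, we put $p'=p/(p-1)$ and $\sigma=w^{-1/(p-1)}$. We use the letters $w$ and $\sigma$ also for the measures $w\,d\mu$ and $\sigma\,d\mu$. The characteristic $[w]_{p,\rho}$ is defined by \eqref{char}, with balls centered on $\supp\mu$.
\end{defin}

Assume that $[w]_{p,\rho}<\infty$. Then $w$ and $\sigma$ are finite on balls, so every $f\in L^p(w)$ with bounded support belongs to $L^1(\mu)$. In Theorem \ref{main}, the bound for $T_*$ is understood for such $f$. The bound for $T$ is understood for bounded functions with bounded support, and extends to $L^p(w)$ by density. By H\"older's inequality,
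\begin{equation}\label{holder}
\mu(E)^p\le w(E)\,\sigma(E)^{p-1}\qquad\text{for all Borel sets }E .
\end{equation}
Taking for $E$ a doubling ball, we see that $[w]_{p,\rho}\ge\beta^{-p}$.

The weighted estimate that we need will be proved in Section \ref{martsec}.

\begin{theorem}\label{sparse}
For every sparse scheme and every $k\ge0$,
\[
\|S_kf\|_{L^p(w)}\lesssim(k+1)\,[w]_{p,\rho}^{\max(1,\frac1{p-1})}\|f\|_{L^p(w)} .
\]
\end{theorem}

\subsection{Proof of Theorem \ref{main}}
Let $f\in L^p(w)$ have bounded support. By Theorems \ref{dom} and \ref{sparse}, for every bounded Borel set $X_0$,
\[
\|\one_{X_0}T_*f\|_{L^p(w)}\lesssim\sum_{k\ge0}(k+1)2^{-k}\,[w]_{p,\rho}^{\max(1,\frac1{p-1})}\|f\|_{L^p(w)} .
\]
Letting $X_0$ increase to $X$ gives the bound for $T_*$. Since $[w]_{p,\rho}\ge\beta^{-p}$, the bound for $T$ will follow from the inequality
\begin{equation}\label{TvsTstar}
|Tf|\le T_*f+C|f|\quad\text{a.e., for $f\in L^2(\mu)$ with bounded support.}
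\end{equation}
We recall the classical argument, to make clear that it needs no differentiation theorem.

By the case $p=2$, $w\equiv1$ of what we have just proved, the $T_s$ extend to uniformly bounded operators on the separable space $L^2(\mu)$. Let $T_0$ be their weak operator limit along some sequence $s_j\to0$. If $f\in L^2(\mu)$ has bounded support, then $|T_0f|\le T_*f$ a.e., and $T_0f=Tf$ a.e.\ outside $\supp f$. So the bounded operator $W=T-T_0$ satisfies $W(f\one_F)=0$ a.e.\ outside $F$, for every $f\in L^2(\mu)$ and every bounded closed set $F$.

Finite Borel measures on a metric space are inner regular with respect to closed sets. By continuity of $W$, the last property therefore holds for every Borel set $F$. Applying it to $F$ and to $X\setminus F$, we get $W(f\one_F)=\one_FWf$. Hence $W$ is multiplication by a function bounded by $\|W\|\lesssim1$, and \eqref{TvsTstar} follows. \qed

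\subsection{Comparison with earlier results}\label{compare}

\begin{remark}[David--Mattila cells]
The cells of generation $j$ in \cite{VZ} partition $X$, and the radii of their balls $B(Q)$ lie in $[A_0^{-j},C_0A_0^{-j}]$, where $A_0,C_0$ are the parameters of the lattice. We take the lattice at all scales and put $\rho=(\alpha+29)C_0A_0$. Given a ball $B$ with radius in $(A_0^{-j-1},A_0^{-j}]$, consider the cells $Q$ of generation $j$ which meet $B$. They satisfy $B\subset200B(Q)$ and $Q\subset\alpha B(Q)\subset\rho B$. For $p=2$ we obtain
\[
w(B)\sigma(B)\le\sum_Qw(Q)\,\sigma(200B(Q))\le V(w)\sum_Q\mu(Q)\,\mu(\alpha B(Q))\le V(w)\,\mu(\rho B)^2 .
\]
Thus $[w]_{2,\rho}\le V(w)$.
\end{remark}

\begin{remark}[Examples on the line]
Let $d\mu=e^{-|x|}dx$ on $\R$ and $\lambda(x,r)=2r$. Let $w=e^\phi$, where $\phi$ is $2$-Lipschitz and $|\phi(x)|\le|x|/2$. Then $[w]_{2,3}<\infty$. Indeed, let $I$ be an interval of length $l$. If $0\notin3I$, then $w(I)\sigma(I)\le e^{2l}\mu(I)^2\le\mu(3I)^2$. If $0\in3I$, then $w(I)$ and $\sigma(I)$ are at most $\min(l,4)$, while $\mu(3I)\ge1-e^{-3l/2}$.

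If $\phi'=2$ on arbitrarily long intervals $I\subset(0,\infty)$, then $w\notin A_2$, because on these intervals $w(I)\sigma(I)/\mu(I)^2\ge(e^l-1)(1-e^{-3l})/3$.

On the line, the bound of \cite{VZ} is also stated with intervals. It is the smaller of $\sup_I\langle\sigma\rangle_{30I}\langle w\rangle_I$ and $\sup_I\langle w\rangle_{30I}\langle\sigma\rangle_I$, where the brackets denote $\mu$-averages. For $\phi(x)=x/2$ both suprema are infinite, as the intervals $\pm[a,2a]$ with $a\to\infty$ show. Theorem \ref{main} applies to all these weights.
\end{remark}

\begin{remark}[Independence of the dimension]
Let $\mu$ be a measure on $\R^d$, or on a separable Hilbert space, with $\mu(B(x,r))\le r^n$. For a unit vector $e$, the Riesz kernel $\langle x-y,e\rangle/|x-y|^{n+1}$ has constants depending only on $n$. If an operator with this kernel is bounded on $L^2(\mu)$, then the constant in Theorem \ref{main} depends only on that norm and on $n,p,\rho$. The ambient dimension does not enter.
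\end{remark}

\section{The weak type estimate via the Vitali lemma}\label{weaksec}

Here we prove Lemma \ref{weak}. The weak type of $T_*$ is known for measures of polynomial growth \cite{NTV}, and for upper doubling measures on geometrically doubling spaces \cite{HLYY}. Neither statement covers our setting, so we give a full proof. We begin with a Cotlar type argument from \cite{NTV}.

\begin{lemma}\label{cotlar}
If $f\in L^1(\mu)\cap L^2(\mu)$, then $\mu\{T_*f>t\}\lesssim t^{-2}\|f\|_2^2$ for all $t>0$. Consequently, $\int_ET_*f\,d\mu\lesssim\mu(E)^{1/2}\|f\|_2$ for every Borel set $E$ of finite measure.
\end{lemma}

\begin{proof}
Since $T_*f\le\liminf_jT_*(f\one_{B(x_0,j)})$, we may assume that $f$ has bounded support. Fix $x$ and $s>0$, and let $B=B(x,r)$ be the first doubling ball among $B(x,\Lambda^ks)$, $k\ge0$. Put $f_1=f\one_{\{d(x,\cdot)\le2r\}}$. By Lemma \ref{kernel},
\[
|T_sf(x)-T_{2r}f(x)|+|T_{2r}f(x)-T(f-f_1)(z)|\lesssim Mf(x)\qquad\text{for a.e. }z\in B .
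\]
Average over $z\in B$, and use the Cauchy--Schwarz inequality and the $L^2$ bound for $T$. This gives
\[
|T_sf(x)|^2\lesssim Mf(x)^2+\frac1{\mu(B)}\int_B|Tf|^2\,d\mu+\frac1{\mu(B)}\int_{3B}|f|^2\,d\mu .
\]
As $\mu(15B)\le\beta\mu(B)$, we get $(T_*f)^2\lesssim M(|f|^2+|Tf|^2)$. The first claim now follows from the weak type of $M$. The second follows by integrating $\min(\mu(E),Ct^{-2}\|f\|_2^2)$ in $t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{weak}]
\emph{Reduction to $T_*$.} Let $d(x,y)<\Lambda s$. If $d(x,z)>2\Lambda s$, then $d(y,z)>s$. So \eqref{size} and Lemma \ref{kernel}(b) give
\[
|T_sf(y)-T_{2\Lambda s}f(x)|\lesssim Mf(x)+\frac1{\lambda(y,s)}\int_{B(x,3\Lambda s)}|f|\,d\mu\lesssim Mf(x),
\]
where we used $\mu(B(x,15\Lambda s))\le\lambda(y,16\Lambda s)\lesssim\lambda(y,s)$. Thus $\cN f\le T_*f+CMf$. It suffices to prove that
\begin{equation}\label{weakeps}
\mu\Big\{\sup_{s\ge\ep}|T_sf|>Ct\Big\}\lesssim\|f\|_1/t
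\end{equation}
uniformly in $\ep>0$. We may assume that $\mu(X)>\|f\|_1/t$.

\emph{The decomposition.} Let $F=\supp f$. Call a radius $r$ \emph{heavy} for $y\in F$ if
\[
\int_{B(y,r)}|f|\,d\mu>t\,\mu(B(y,5r)).
\]
Since $F$ is bounded and $\mu(X)>\|f\|_1/t$, the heavy radii are uniformly bounded. Let $\ell(y)$ be the largest heavy radius of the form $2^j\ep$, $j\ge0$, and let $\ell(y)=\ep$ if there is none. Let $\Omega$ be the union of the balls $B(y,\ell(y))$ for which $\ell(y)$ is heavy. The Vitali lemma gives $\mu(\Omega)\le\|f\|_1/t$.

Let $R_y=B(y,\hat\ell(y))$ be the first doubling ball among $B(y,\Lambda^k\ell(y))$, $k\ge0$. The functions $\ell$ and $\hat\ell$ are Borel, because integrals over open balls of a fixed radius are lower semicontinuous in the center. The radius $4\hat\ell(y)$ has the form $2^j\ep$ and exceeds $\ell(y)$, so it is not heavy. Hence
\begin{equation}\label{light}
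\int_{4R_y}|f|\,d\mu\le t\,\mu(20R_y)\le\beta t\,\mu(R_y).
\end{equation}
As in \cite{Tol01}, we spread the mass of $f$ over doubling balls. Put
\[
\phi_y=\frac{\one_{R_y}}{\mu(R_y)},\qquad g=\int_F\phi_y\,f(y)\,d\mu(y).
\]
Then $\|g\|_1\le\|f\|_1$. If $\hat\ell(y')\le\hat\ell(y)$, then $\int\phi_y\phi_{y'}\,d\mu$ is at most $1/\mu(R_y)$, and it vanishes unless $y'\in2R_y$. By symmetry and \eqref{light},
\[
\|g\|_2^2\le2\int_F\frac{|f(y)|}{\mu(R_y)}\int_{2R_y}|f(y')|\,d\mu(y')\,d\mu(y)\le2\beta t\|f\|_1 .
\]
So Lemma \ref{cotlar} gives $\mu\{T_*g>t\}\lesssim\|f\|_1/t$.

\emph{The remainder.} Let $x\notin\Omega$ and $s\ge\ep$. By Fubini's theorem,
\[
T_sf(x)-T_sg(x)=\int_F\Delta_s(x,y)f(y)\,d\mu(y),\qquad\Delta_s(x,y)=K(x,y)\one_{\{d(x,y)>s\}}-T_s\phi_y(x).
\]
We always have $|\Delta_s(x,y)|\le2C_K/\lambda(x,s)$. Hence the points $y$ with $d(x,y)\le2s$ contribute at most $CMf(x)$.

Now let $d(x,y)>2s$. Then $d(x,y)\ge\ell(y)$, because either $\ell(y)=\ep$ or $B(y,\ell(y))\subset\Omega$. If moreover $d(x,y)>3\hat\ell(y)$, then $d(x,z)>\frac23d(x,y)>s$ for all $z\in R_y$. It follows that $|\Delta_s(x,y)|\le H(x,y)$, where
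\[
H(x,y)=\begin{cases}
|K(x,y)|\one_{\{d(x,y)\ge\ell(y)\}}+T_*\phi_y(x),& d(x,y)\le3\hat\ell(y),\\[1mm]
\int|K(x,y)-K(x,z)|\,\phi_y(z)\,d\mu(z),& d(x,y)>3\hat\ell(y).
\end{cases}
\]
We claim that $\int H(x,y)\,d\mu(x)\lesssim1$. For the two terms containing $K$, apply parts (a) and (b) of Lemma \ref{kernel} at the point $y$ to the constant function $1$. For the remaining term, Lemma \ref{cotlar} gives
\[
\int_{4R_y}T_*\phi_y\,d\mu\lesssim\mu(4R_y)^{1/2}\mu(R_y)^{-1/2}\le\beta^{1/2}.
\]
Therefore the function $h(x)=\int_FH(x,y)|f(y)|\,d\mu(y)$ satisfies $\|h\|_1\lesssim\|f\|_1$. Outside $\Omega$ we have shown that $\sup_{s\ge\ep}|T_sf|\le T_*g+CMf+h$, and \eqref{weakeps} follows.
\end{proof}

\section{Weighted estimates for sparse schemes via martingales}\label{martsec}

It remains to prove Theorem \ref{sparse}. Fix a sparse scheme and $k\ge0$, and abbreviate $[w]=[w]_{p,\rho}$. We make two reductions in the sum defining $S_k$. By monotone convergence we may keep only the indices $n\le N$, provided that our bounds do not depend on $N$. By Lemma \ref{color}, at the cost of a factor $\beta^2$, we may keep only one color in each $\cS_n$. So we assume that $\cS_n=\emptyset$ for $n>N$, and that for each $n$ the balls $100B$, $B\in\cS_n$, are pairwise disjoint.

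Write $f=\varphi\sigma$, so that $\|f\|_{L^p(w)}=\|\varphi\|_{L^p(\sigma)}$. By duality we have to show that, for all $\varphi,\psi\ge0$,
\begin{equation}\label{goal}
\sum_n\sum_{B\in\cS_n}\int_{5B}\cA_{n+k}(\varphi\sigma)\,\psi\,dw\lesssim(k+1)[w]^{\max(1,\frac1{p-1})}\|\varphi\|_{L^p(\sigma)}\|\psi\|_{L^{p'}(w)} .
\end{equation}

We first turn the balls into a nested family, in the spirit of Christ's construction \cite{Chr}.

\begin{lemma}\label{cells}
To every $B\in\cS_n$ one can assign an open set $Q_B$, called a \emph{cell of generation $n$}, so that the following hold.
\begin{enumerate}
\item[(i)] $50B\subset Q_B\subset100B$. In particular, cells of the same generation are disjoint.
\item[(ii)] A cell of generation greater than $n$ which meets $Q_B$ is contained in $Q_B$.
\item[(iii)] If $Q$ is a cell of generation greater than $m\ge0$, then $\diam Q\le r_m(x)/10$ for all $x\in Q$.
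\end{enumerate}
\end{lemma}

\begin{proof}
Property (iii) for a given cell follows from property (i) for the same cell. Indeed, if $x\in Q\subset100P_n(z)$ and $n>m$, then \eqref{lip} and (S1) give
\[
\diam Q\le200r_n(z)\le400r_n(x)\le400r_m(x)/\Lambda\le r_m(x)/10 .
\]

We argue by downward induction on $n$, starting from $n=N$. For $B=P_n(z)\in\cS_n$, let $Q_B$ be the union of $50B$ and of all cells of later generations which meet $50B$. By (iii) and \eqref{lip}, these cells have diameter at most $\frac3{20}r_n(z)$. This gives (i).

To check (ii), let $Q$ be a later cell which meets $Q_B$. If it meets $50B$, then $Q\subset Q_B$ by definition. Otherwise $Q$ meets a later cell $Q'$ which meets $50B$. By the induction hypothesis one of $Q,Q'$ contains the other. Since $Q$ misses $50B$, we must have $Q\subset Q'\subset Q_B$.
\end{proof}

For $m\ge0$, let $\cF_m$ be the $\sigma$-algebra of all Borel sets $F$ such that every cell of generation at least $m$ is contained in $F$ or is disjoint from $F$. Then $\cF_m\subset\cF_{m+1}$. We call the maximal cells of generation at least $m$ the \emph{atoms} of $\cF_m$. They are disjoint, and by Lemma \ref{cells} every cell of generation $m$ is an atom of $\cF_m$.

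For $\nu\in\{\sigma,w\}$, let $\E^\nu_m$ be the conditional expectation with respect to $\cF_m$ and $\nu$. It replaces a function by its $\nu$-average on each atom, and leaves it unchanged outside the atoms.

The next lemma is the only place where the $A_p$ condition is applied to balls that may be non-doubling.

\begin{lemma}\label{single}
For all $m\ge0$ and $\varphi,\psi\ge0$,
\[
\int\cA_m(\varphi\sigma)\,\psi\,dw\le[w]^{1/p}\,\|\E^\sigma_{m+1}\varphi\|_{L^p(\sigma)}\,\|\E^w_{m+1}\psi\|_{L^{p'}(w)} .
\]
\end{lemma}

\begin{proof}
Write $r=r_m$, $P=P_m$ and $h=\E^\sigma_{m+1}\varphi$. Put
\[
G(x)=\frac1{\mu(\frac\Lambda8P(x))}\int_{50P(x)}h\,d\sigma\quad\text{if }r(x)>0,
\]
and $G(x)=0$ otherwise. We claim that
\begin{equation}\label{AG}
\cA_m(\varphi\sigma)(x)\le G(x')\qquad\text{if $x'=x$, or if $x,x'$ lie in the same atom of $\cF_{m+1}$.}
\end{equation}
We may assume that $r(x)>0$. Let $Y\in\cF_{m+1}$ be the union of $20P(x)$ and of all atoms of $\cF_{m+1}$ which meet it. By Lemma \ref{cells}(iii) and \eqref{lip}, $Y\subset21P(x)$. Also $d(x,x')\le r(x)/10$, so \eqref{lip} gives $21P(x)\subset50P(x')$ and $\frac\Lambda8P(x')\subset\frac\Lambda4P(x)$. Since
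\[
\int_{20P(x)}\varphi\,d\sigma\le\int_Y\varphi\,d\sigma=\int_Yh\,d\sigma,
\]
the claim follows.

On an atom $Q$, \eqref{AG} gives
\[
\int_Q\cA_m(\varphi\sigma)\,\psi\,dw\le\inf_QG\cdot\int_Q\psi\,dw\le\int_QG\,\E^w_{m+1}\psi\,dw .
\]
Outside the atoms we use \eqref{AG} with $x'=x$. Altogether,
\[
\int\cA_m(\varphi\sigma)\,\psi\,dw\le\int G\,\E^w_{m+1}\psi\,dw ,
\]
and it suffices to prove that $\|G\|_{L^p(w)}^p\le[w]\,\|h\|_{L^p(\sigma)}^p$.

Put $B_y=200P(y)$. If $y\in50P(x)$, then by \eqref{lip} and the choice of $\Lambda$,
\[
x\in50P(x)\subset B_y,\qquad\rho B_y\subset(50+300\rho)P(x)\subset\tfrac\Lambda8P(x).
\]
By H\"older's inequality and Fubini's theorem,
\begin{align*}
\int G^p\,dw&\le\int_{\{r>0\}}\frac{\sigma(50P(x))^{p-1}}{\mu(\frac\Lambda8P(x))^p}\int_{50P(x)}h(y)^p\,d\sigma(y)\,dw(x)\\
&\le\int_{\{r>0\}}h(y)^p\,\frac{w(B_y)\,\sigma(B_y)^{p-1}}{\mu(\rho B_y)^p}\,d\sigma(y)\le[w]\int h^p\,d\sigma .\qedhere
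\end{align*}
\end{proof}

We also need a form of the Carleson embedding theorem in which the averages are taken $j$ generations below the cell.

\begin{lemma}\label{carleson}
Let $\nu\in\{\sigma,w\}$, $1<q<\infty$, $j\ge0$ and $0\le h\in L^q(\nu)$. Then
\[
\sum_n\sum_{B\in\cS_n}\frac{\nu(E_B)}{\nu(Q_B)}\int_{Q_B}(\E^\nu_{n+j}h)^q\,d\nu\le(j+1)(q')^q\int h^q\,d\nu .
\]
\end{lemma}

\begin{proof}
Let $h^*=\sup_m\E^\nu_mh$. Fix $t>0$ and put $\tau=\inf\{m\ge0:\E^\nu_mh>t\}$, so that $\{\tau<\infty\}=\{h^*>t\}$. For $B\in\cS_n$, the set $\{\tau\le n\}\in\cF_n$ either contains $Q_B$ or is disjoint from it. Since $E_B\subset Q_B$, it follows that
\[
\frac{\nu(E_B)}{\nu(Q_B)}\,\nu\big(Q_B\cap\{\E^\nu_{n+j}h>t\}\big)\le\nu\big(E_B\cap\{\tau\le n\}\big)+\nu\big(Q_B\cap\{n<\tau\le n+j\}\big).
\]
Sum over $n$ and $B$. All the sets $E_B$ are disjoint, so the first terms add up to at most $\nu\{h^*>t\}$. The cells of one generation are disjoint, so the second terms add up to at most $j\,\nu\{h^*>t\}$. Now integrate against $qt^{q-1}dt$ and use Doob's inequality $\|h^*\|_{L^q(\nu)}\le q'\|h\|_{L^q(\nu)}$.
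\end{proof}

\begin{proof}[Proof of Theorem \ref{sparse}]
Let $B\in\cS_n$ and $x\in5B$. By (S1) and \eqref{lip},
\[
20P_{n+k}(x)\subset20P_n(x)\subset50B\subset Q_B .
\]
So in the term of \eqref{goal} indexed by $B$ we may replace $\varphi$ and $\psi$ by $\varphi\one_{Q_B}$ and $\psi\one_{Q_B}$. Since $Q_B\in\cF_n\subset\cF_{n+k+1}$, Lemma \ref{single} bounds this term by $[w]^{1/p}a_Bb_B$, where
\[
a_B^p=\int_{Q_B}(\E^\sigma_{n+k+1}\varphi)^p\,d\sigma,\qquad b_B^{p'}=\int_{Q_B}(\E^w_{n+k+1}\psi)^{p'}\,dw .
\]
Put $u_B=w(Q_B)/w(E_B)\ge1$ and $v_B=\sigma(Q_B)/\sigma(E_B)\ge1$. By H\"older's inequality and Lemma \ref{carleson} with $j=k+1$,
\begin{equation}\label{sumab}
\begin{split}
\sum_Ba_Bb_B&\le\sup_B\big(u_B^{p-1}v_B\big)^{1/p}\Big(\sum_B\frac{a_B^p}{v_B}\Big)^{1/p}\Big(\sum_B\frac{b_B^{p'}}{u_B}\Big)^{1/p'}\\
&\le pp'(k+2)\,\sup_B\big(u_B^{p-1}v_B\big)^{1/p}\,\|\varphi\|_{L^p(\sigma)}\|\psi\|_{L^{p'}(w)} .
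\end{split}
\end{equation}

The supremum involves only the doubling balls $B$. Since $Q_B\subset100B$ and $100\rho\le\Lambda$, properties (S2), (S3) and inequality \eqref{holder} give
\[
w(Q_B)\,\sigma(Q_B)^{p-1}\le[w]\,\mu(\Lambda B)^p\le(2\beta)^p[w]\,\mu(E_B)^p\le(2\beta)^p[w]\,w(E_B)\,\sigma(E_B)^{p-1}.
\]
That is, $u_Bv_B^{p-1}\le(2\beta)^p[w]$. Let $\theta=\max(p-1,\frac1{p-1})$. As $u_B,v_B\ge1$,
\[
u_B^{p-1}v_B\le\big(u_Bv_B^{p-1}\big)^\theta\lesssim[w]^\theta .
\]
By \eqref{sumab}, the left side of \eqref{goal} is therefore at most
\[
C(k+1)\,[w]^{(1+\theta)/p}\,\|\varphi\|_{L^p(\sigma)}\|\psi\|_{L^{p'}(w)} .
\]
Since $(1+\theta)/p=\max(1,\frac1{p-1})$, this is \eqref{goal}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AV} T.~C. Anderson, A. Vagharshakyan, \emph{A simple proof of the sharp weighted estimate for Calder\'on--Zygmund operators on homogeneous spaces}, J. Geom. Anal. 24 (2014).

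\bibitem{Buc} S.~M. Buckley, \emph{Estimates for operator norms on weighted spaces and reverse Jensen inequalities}, Trans. Amer. Math. Soc. 340 (1993).

\bibitem{Chr} M. Christ, \emph{A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral}, Colloq. Math. 60/61 (1990).

\bibitem{CDPV} J.~M. Conde-Alonso, F. Di Plinio, I. Parissis, M.~N. Vempati, \emph{A metric approach to sparse domination}, arXiv:2009.00336.

\bibitem{CP} J.~M. Conde-Alonso, J. Parcet, \emph{Nondoubling Calder\'on--Zygmund theory: a dyadic approach}, J. Fourier Anal. Appl. 25 (2019); arXiv:1604.03711.

\bibitem{CMP} D. Cruz-Uribe, J.~M. Martell, C. P\'erez, \emph{Sharp weighted estimates for classical operators}, Adv. Math. 229 (2012).

\bibitem{GL} F. Gon\c{c}alves, E. Lorist, \emph{Sharp mixed $A_p$--$A_\infty$ estimates for sparse operators on filtered and nonhomogeneous measure spaces}, arXiv:2609.20531.

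\bibitem{HY} G. Hu, D. Yang, \emph{Weighted norm inequalities for maximal singular integrals with nondoubling measures}, Studia Math. 187 (2008), 101--123.

\bibitem{Hyt10} T. Hyt\"onen, \emph{A framework for non-homogeneous analysis on metric spaces, and the RBMO space of Tolsa}, Publ. Mat. 54 (2010).

\bibitem{Hyt} T. Hyt\"onen, \emph{The sharp weighted bound for general Calder\'on--Zygmund operators}, Ann. of Math. 175 (2012).

\bibitem{HLYY} T. Hyt\"onen, S. Liu, Da. Yang, Do. Yang, \emph{Boundedness of Calder\'on--Zygmund operators on non-homogeneous metric measure spaces}, Canad. J. Math. 64 (2012).

\bibitem{HYY} T. Hyt\"onen, Da. Yang, Do. Yang, \emph{The Hardy space $H^1$ on non-homogeneous metric spaces}, Math. Proc. Cambridge Philos. Soc. 153 (2012).

\bibitem{Kom} Y. Komori, \emph{Weighted estimates for operators generated by maximal functions on nonhomogeneous spaces}, Georgian Math. J. 12 (2005).

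\bibitem{Lac} M.~T. Lacey, \emph{An elementary proof of the $A_2$ bound}, Israel J. Math. 217 (2017).

\bibitem{Ler} A.~K. Lerner, \emph{On pointwise estimates involving sparse operators}, New York J. Math. 22 (2016).

\bibitem{Lor} E. Lorist, \emph{On pointwise $\ell^r$-sparse domination in a space of homogeneous type}, arXiv:1907.00690.

\bibitem{Moen} K. Moen, \emph{Sharp weighted bounds without testing or extrapolation}, Arch. Math. 99 (2012).

\bibitem{NRV} F. Nazarov, A. Reznikov, A. Volberg, \emph{The proof of $A_2$ conjecture in a geometrically doubling metric space}, Indiana Univ. Math. J. 62 (2013).

\bibitem{NTV} F. Nazarov, S. Treil, A. Volberg, \emph{Weak type estimates and Cotlar inequalities for Calder\'on--Zygmund operators on nonhomogeneous spaces}, Internat. Math. Res. Notices (1998), no.~9.

\bibitem{OP} J. Orobitg, C. P\'erez, \emph{$A_p$ weights for nondoubling measures in $\R^n$ and applications}, Trans. Amer. Math. Soc. 354 (2002), 2013--2033.

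\bibitem{TTV} C. Thiele, S. Treil, A. Volberg, \emph{Weighted martingale multipliers in the non-homogeneous setting and outer measure spaces}, Adv. Math. 285 (2015).

\bibitem{Tol01} X. Tolsa, \emph{A proof of the weak $(1,1)$ inequality for singular integrals with non doubling measures based on a Calder\'on--Zygmund decomposition}, Publ. Mat. 45 (2001).

\bibitem{Tol07} X. Tolsa, \emph{Weighted norm inequalities for Calder\'on--Zygmund operators without doubling conditions}, Publ. Mat. 51 (2007); arXiv:math/0101192.

\bibitem{Vil} P. Villarroya, \emph{Sparse domination of singular bilinear forms on non-homogeneous spaces}, arXiv:2401.13130.

\bibitem{VZ} A. Volberg, P. Zorin-Kranich, \emph{Sparse domination on non-homogeneous spaces with an application to $A_p$ weights}, Rev. Mat. Iberoam. 34 (2018); arXiv:1606.03340.

\end{thebibliography}

\end{document}
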